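\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsthm,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cF}{{\mathcal F}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}

\title{Obstructions to flips on triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $n$ random points in $\R^d$, $d\ge3$, drawn from any density, have with probability tending to one exponentially many triangulations no two of which are related by geometric bistellar flips. We also show that it is PSPACE-complete to decide whether two triangulations of a point set in $\R^3$ are related by flips.
\end{abstract}

Let $A$ be a finite set in $\R^d$ in general position, that is, with no $d+1$ points in a hyperplane. A {\em triangulation} $\alpha A$ is a set of $d$-simplices with vertices in $A$ that meet face to face and whose union is the convex hull of $A$. It is {\em full} if every point of $A$ is a vertex. Any $d+2$ points of $A$ have exactly two triangulations. If $\alpha A$ contains one of them, it may be exchanged for the other, and this move is called a {\em flip}. In $\R^3$ a flip exchanges two tetrahedra with three, or one with four. We write $\alpha A\sim\beta A$ if finitely many flips lead from $\alpha A$ to $\beta A$. Our first result says that, from dimension three on, flips fail to connect the triangulations of a typical large set.

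\begin{theorem}\label{random}
Let $d\ge3$ and let $\mu$ be a probability measure on $\R^d$ with a density. There is $c>0$ such that, with probability tending to $1$ as $n\to\infty$, a set of $n$ independent points with distribution $\mu$ has at least $2^{cn}$ full triangulations no two of which are related by flips.
\end{theorem}

When new vertices may be placed freely, local moves connect all triangulations. For bisections of simplices and their inverses this is the theorem of Ludwig and Reitzner \cite{LR}, and Adiprasito and Pak \cite{AP} showed that two triangulations even have a common stellar subdivision. When the vertices are confined to $A$, flips connect all triangulations in the plane (Lawson \cite{Lawson}) and all regular triangulations in every dimension (Gel'fand, Kapranov and Zelevinsky \cite{GKZ}). Santos \cite{Santos00,Santos05} found highly symmetric sets in dimensions five and six for which flips do not suffice, and announced one in general position in dimension six \cite{Santos06}. The question in $\R^3$ was raised in \cite{EPW,Joe}. It is listed as open in \cite{MO} and, together with the case of $\R^4$, in \cite{Santos06}. Khoury \cite{Khoury} recently proved that flips connect the full triangulations of up to eight points in $\R^3$. Theorem \ref{random} contains a negative answer for every $d\ge3$, but its point is that no special choice of $A$ is needed.

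One may therefore ask for a criterion that tells when $\alpha A\sim\beta A$. Our second result shows that this question is as hard as a question of its kind can be.

\begin{theorem}\label{pspace}
It is PSPACE-complete to decide, for a set $A$ of rational points in general position in $\R^3$ and full triangulations $\alpha A$ and $\beta A$, whether $\alpha A\sim\beta A$. This remains true if only the flips between two and three tetrahedra are allowed.
\end{theorem}

In particular, unless NP $=$ PSPACE, there are no polynomial certificates for $\alpha A\sim\beta A$, and none for its failure. In the plane only the number of flips needed is hard to compute; see \cite{Dorfer}.

Both theorems rest on a triangulation of a tetrahedron that contains a set of very flat tetrahedra which no flip can remove, even in the presence of further points. The idea of looking for a subcomplex preserved by all flips is due to Santos \cite{Santos05}. For Theorem \ref{pspace} we also use Sch\"onhardt's twisted prism \cite{Sch} as a niche that only a few points can see. This device is due to Ruppert and Seidel \cite{RS} and was developed further in \cite{BDR}. Our sets are not in convex position, and we prove nothing about that case.

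\section{Proof of Theorem \ref{random}}

Square brackets denote convex hulls. The following three facts are used throughout the paper.
\begin{itemize}
\item[(B)] Every finite geometric simplicial complex in a tetrahedron is a subcomplex of a triangulation of that tetrahedron (Bing \cite[Section I.2]{Bing}; see also \cite[Lemma 5.1]{AP}).
\item[(M)] Let finitely many $d$-simplices lie in a $d$-polytope. Suppose that their facets in the boundary of the polytope cover it once, and that every other facet belongs to exactly two of the simplices, which lie on opposite sides of it. Then the simplices form a triangulation \cite[Section 4.5]{DRS}.
\item[(R)] Given heights $\omega:A\to\R$, the affinely spanning subsets of $A$ on which an affine minorant agrees with $\omega$ are the {\em cells} of a subdivision, which is called {\em regular}. The heights that give a fixed triangulation form an open convex cone, and two triangulations whose cones share a facet differ by a flip \cite[Chapter 7]{GKZ}.
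\end{itemize}

Identify $y\in\R^d$ with $(y,1)\in\R^{d+1}$. Every vector of $\R^{d+1}$ then has coordinates with respect to the vertices of a $d$-simplex. Let $\cK$ be a finite set of $d$-simplices. A vector $y\ne0$ is {\em harmless} for $\cK$ if the following holds for each $S\in\cK$ of which $y$ is not a vertex. The vertices of $S$ at which $y$ has non-negative coordinates are also vertices of some $S'\in\cK$, and $S'$ has a vertex that is neither a vertex of $S$ nor a multiple of $y$. This property survives small motions of all the points involved.

\begin{lemma}\label{rigid}
Let every point of $A$ be harmless for $\cK$. If $\cK\subset\alpha A$ and $\alpha A\sim\beta A$, then $\cK\subset\beta A$.
\end{lemma}

\begin{proof}
Suppose that a flip of $\alpha A$ removes $S\in\cK$. It takes place in $[S,y]$ for some $y\in A$. Let $F$ be the face of $S$ spanned by the vertices at which $y$ has positive coordinates. Then $F$ contains the Radon point of the $d+2$ points, which is interior to $[S,y]$. Since $S'\supset F$, the flip also removes $S'$. So every vertex of $S'$ is $y$ or a vertex of $S$, a contradiction.
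\end{proof}

Let $P\subset\R^3$ be a polyhedron with rational vertices and triangular faces. A {\em lock} on $P$ is a triangulation of $P$ that depends on a small parameter $\eta>0$, together with a subset $\cK$ and a finite set $\cF$ of rational affine functions, none of them constant. We require the following for all small $\eta$.
\begin{itemize}
\item[(L1)] The combinatorial type is fixed and the boundary of $P$ is not subdivided. The vertices are rational functions of $\eta$ over $\mathbb Q$ without a pole at $0$.
\item[(L2)] Every vertex is harmless for $\cK$.
\item[(L3)] For a fixed constant $C$, a vector $y\in\R^4$ is harmless for $\cK$ if $|f(y)|>C\eta|y|$ for all $f\in\cF$.
\end{itemize}
The zero sets of the functions in $\cF$ are the {\em planes} of the lock.

\begin{proposition}
Let $T$ be a rational tetrahedron and $E$ an edge of $T$. There is a lock on $T$ such that $E$ is an edge of a member of $\cK$.
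\end{proposition}

The proposition is proved in the next section. Here we deduce Theorem \ref{random}. The idea is that a lock may be squeezed into a slab of width about $1/n$, and that there is room for $n$ such slabs.

First we pass to $\R^d\supset\R^3$. If $d>3$, choose an interior point $o$ of $T$ on no plane of the lock, and a simplex $[v_0,\dots,v_{d-3}]$ with centroid $o$ in an affine subspace complementary to $\R^3$. Joining each tetrahedron of the lock to each facet of this simplex triangulates the simplicial polytope $[T,v_0,\dots,v_{d-3}]$. Replace $\cK$ by the set of the simplices $[S,v_1,\dots,v_{d-3}]$, $S\in\cK$. Let $\pi:\R^{d+1}\to\R^4$ be the projection whose kernel is spanned by $v_1,\dots,v_{d-3}$. At the vertices of $S$, the vectors $y$ and $\pi y$ have the same coordinates, and $\pi v_0$ is a positive multiple of $o$. So for small $\eta$ all vertices are harmless, and so is any given $y$ with $f(\pi y)\ne0$ for all $f\in\cF$.

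Write $y=(y',y_d)$, where the last axis is chosen so that no $f\circ\pi$ vanishes on its direction. Fix $\eta$ so that both directions of this axis are harmless. Then so are all nearby vectors, also after a small motion of the vertices. Rescale first $y'$ and then $y_d$. We obtain disjoint open sets
$$U_1,\dots,U_N\subset\{|y'|<1/2,\ |y_d|<1\},$$
all of the same volume $u$, with the following property. If $B$ is in general position and consists of one point from each $U_i$, then $B$ has a full triangulation containing a copy of $\cK$, and all points of $B$ and all points outside
$$Z=\{|y_d|<1+|y'|\}$$
are harmless for this copy. The set $B$ also has a full triangulation that does not contain $\cK$. Indeed, triangulate its extreme points and insert the other points one by one. Each insertion is a flip, so Lemma \ref{rigid} applies.

By Lebesgue's density theorem, we may assume after a homothety that the density of $\mu$ is at least some $\rho>0$ on the unit ball, except on a set of volume $u/64$. For $k=1,\dots,n$ set
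$$g_k(y)=\Big(y',\ \frac k{2n}+\frac{y_d}{8n}\Big),$$
and let $\nu(y)$ be the number of $k$ with $y\in g_kZ$. Then $\nu(y)\le\min(n,2+|y|)$, and $\nu(y)=0$ unless $|y_d|\le1+|y|/n$. Under a random rotation of $y$, the last inequality has probability $O(1/|y|+1/n)$. So the rotational means of $\nu(y)$ and $\nu(y)^2$ are at most $c_1$ and $c_1\min(n,2+|y|)$, where $c_1$ depends only on $d$. By dominated convergence and Markov's inequality, we can rotate $\mu$, depending on $n$, so that
\begin{equation}\label{nu}
\int\nu\,d\mu\le3c_1\qquad\hbox{and}\qquad\int\nu^2\,d\mu=o(n).
\end{equation}

The sets $g_kU_i$ are disjoint subsets of the unit ball of volume $u/(8n)$. Hence, for at least $3n/4$ values of $k$, we have $\mu(g_kU_i)\ge\rho u/(16n)$ for all $i$. By \eqref{nu}, $\mu(g_kZ)\le12c_1/n$ for at least $3n/4$ values of $k$. Let $A$ be the random set. Call $k$ {\em good} if $B_k=A\cap g_kZ$ consists of exactly one point from each $g_kU_i$. This has probability
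$$n(n-1)\cdots(n-N+1)\,(1-\mu(g_kZ))^{n-N}\prod_{i=1}^N\mu(g_kU_i),$$
which for large $n$ is bounded away from $0$ for at least $n/2$ values of $k$. Replacing a point $y$ of $A$ by $z$ changes the number of good $k$ by at most $\nu(y)+\nu(z)$. By the Efron--Stein inequality and \eqref{nu}, this number has variance $o(n^2)$. So it is at least $cn$ with probability tending to $1$.

Almost surely $A$ is in general position. For each good $k$, let $I_k$ be the interval spanned by the last coordinates of $B_k$. These intervals are disjoint, and no other point of $A$ has its last coordinate in $I_k$. Take as heights a convex function of $y_d$ that is affine on each $I_k$ and strictly convex elsewhere. In the resulting subdivision, each good $B_k$ is a cell and every point of $A$ belongs to a cell. By general position the proper faces of the cells are simplices. So we may choose full triangulations of the cells independently, and for each good $k$ we may or may not include the copy of $\cK$. By Lemma \ref{rigid}, flips do not change which copies are present. This proves Theorem \ref{random}.

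\section{Proof of the Proposition}

A tetrahedron that is nearly a plane convex quadrilateral can be removed, with the help of a point off its plane, only together with one of its diagonals. So we look for quadrilaterals whose diagonals all lie on sides of other quadrilaterals.

Let $\cQ$ be a finite set of convex quadrilaterals in $\R^3$. Their corners are called {\em nodes}, and the {\em centre} of a quadrilateral is the point where its diagonals cross. We call $\cQ$ {\em closed} if it has the following properties.
\begin{itemize}
\item[(C1)] Each diagonal $D$ of each $Q\in\cQ$ lies on a side of some $H(D)\in\cQ$, its {\em holder}, which is not in the plane of $Q$. The two holders of $Q$ lie on opposite sides of this plane.
\item[(C2)] Apart from the intersections $Q\cap H(D)=D$, and the centre of $Q$ in which its two holders meet, two quadrilaterals share at most one point, and this point is a node.
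\item[(C3)] The nodes in $Q$ can be named $p,q,c_0,\dots,c_k$ so that $p,q,c_k,c_0$ are the corners in cyclic order and $c_0,\dots,c_k$ lie in this order on one side, the {\em base}. They cut the boundary of $Q$ into {\em border edges}. The diagonals held by $Q$ are distinct border edges.
\item[(C4)] Each node lies in at most three quadrilaterals, and their planes have independent normals.
\end{itemize}
By (C4), any small motion of the planes can be followed by a small motion of the nodes. A {\em bending} of $\cQ$ is a motion of the nodes with the following result for each $Q$. Its nodes are still coplanar, $c_0,\dots,c_k$ are the consecutive vertices of a convex polygon, and $c_1,\dots,c_{k-1}$ are interior to the triangle spanned by $c_0$, $c_k$ and the centre.

Our building block is the following. Let $[a,b_1,b_2,b_3]$ be a tetrahedron, with indices modulo $3$. Choose $x_j$ inside the edge $[a,b_{j-1}]$, and $d_j$ beyond $x_j$ on the line $L_j$ from $b_j$ to $x_j$. The quadrilaterals
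$$K_j=[a,b_j,b_{j-1},d_j],\qquad j=1,2,3,$$
form a {\em rod} with apex $a$. Let $\Pi_j$ be the plane of $K_j$. The diagonal $[a,b_{j-1}]$ of $K_j$ is held by $K_{j-1}$ from the side of $\Pi_j$ that contains the tetrahedron. The other diagonal $[b_j,d_j]$ is called a {\em bar}, and it needs a holder on the outer side. The rod meets $L_j$ only in this bar. Note that $\Pi_j$ is spanned by $a$ and $L_j$, that $b_j=L_j\cap\Pi_{j+1}$, and that $x_j=L_j\cap\Pi_{j-1}$. So the rod is determined by $a$, the lines $L_j$ and the points $d_j$, and these data may be perturbed.

A {\em model} with direction $u$ is a rod with apex at infinity. Thus each $x_j-b_{j-1}$ is a positive multiple of $u$. We write $v_j=x_j-b_j$ and take $d_j=x_j+\lambda v_j$ with $\lambda>0$. The sum $v_1+v_2+v_3$ is a multiple of $u$, and the lines $L_j$ are pairwise skew.

\begin{lemma}\label{extreme}
Let $\varphi$ be a linear form with $\varphi(u)=0$ and $\varphi(v_j)\ne0$ for all $j$. There is an index $i$ such that, for small $\lambda$, the point $d_i$ is the unique minimum of $\varphi$ among the six points $b_j,d_j$. The same $i$ and the same bound on $\lambda$ serve for all nearby forms that vanish on $u$.
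\end{lemma}

\begin{proof}
The numbers $\varphi(v_j)$ sum to zero, so $\varphi(v_i)<0<\varphi(v_{i-1})$ for some $i$. Put the origin at $x_i$. Then $\varphi(d_i)<0=\varphi(b_{i-1})$,
$$\varphi(b_i)=\varphi(x_{i+1})=-\varphi(v_i)>0\quad\hbox{and}\quad\varphi(b_{i+1})=\varphi(x_{i-1})=\varphi(v_{i-1})>0.$$
Finally, $d_{i\pm1}\to x_{i\pm1}$ as $\lambda\to0$.
\end{proof}

So a thin rod can hold a segment on its side $[a,d_i]$ while staying in a prescribed half-space. The price is three short bars. We pay it by placing these bars at the crossings of a cubic grid, which has many more crossings than lines.

\begin{lemma}\label{closed}
There is a closed set $\cQ$ in a tetrahedron $T$ that meets the boundary of $T$ only in an edge $E$ of $T$. This edge is a border edge and not a diagonal. The set $\cQ$ has arbitrarily small bendings.
\end{lemma}

\begin{proof}
{\em Step 1: the cap.} Use coordinates $\xi_1,\xi_2,\xi_3$, and let a prime denote the half-turn about the $\xi_2$-axis. Set
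$$n_1=(-1,0,0),\quad n_2=(-1,4,0),\quad n_3=(-1,4,4),$$
$$n_4=(-1,2,-1),\quad n_5=(3,8,0),\quad n_6=(-2,2,4),$$
and, with corners in cyclic order,
$$Q_0=[n_1,n_2,n_2',n_1'],\quad Q_1=[n_1,n_5,n_3,n_6],\quad Q_2=[n_1,n_3,n_2,n_4].$$
Their planes are $\xi_3=0$, $2\xi_1-\xi_2+\xi_3=-2$ and $\xi_1=-1$. The {\em cap} consists of $Q_0,Q_1,Q_2,Q_1',Q_2'$, and $E=[n_1,n_1']$. The quadrilateral $Q_1$ holds $[n_1,n_2']$ on its base $[n_1,n_5]$, $Q_2$ holds $[n_1,n_3]$, and $Q_0$ holds $[n_1,n_2]$. The same is true after the half-turn. The only further contacts are the centre of $Q_0$, $Q_1\cap Q_2'=\{n_2'\}$ and $Q_1'\cap Q_2=\{n_2\}$.

Prolong the diagonals $[n_5,n_6]$ and $[n_3,n_4]$ by a quarter of their length at both ends, to segments $J_1$ and $J_2$. Attach to them the vectors $w=(0,0,1)$ and $w=(-1,0,0)$, which point to the sides where holders are missing. The segments $J_1,J_2,J_1',J_2'$ are disjoint and meet the cap only in those diagonals. The rays from their endpoints in direction $(0,1,0)$ miss the cap. For small $\delta$, the parallelogram $J_i+[0,\delta]w$ holds the remaining diagonal of $Q_i$ and meets the other holder in the centre of $Q_i$. The only further contact is that, for $i=2$, it touches $Q_1$ in $n_3$. It does so nowhere else, since it lies in the plane $5\xi_2-2\xi_3=12$ and $Q_1\cap\{\xi_1\le-1\}=[n_1,n_3,n_6]$.

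{\em Step 2: tracks and links.} The standard grid consists of the segments $[0,20]\times\{j\}\times\{k\}$, $1\le j,k\le19$, each with the vector $w=(0,1,-1)$, and of their images under cyclic permutations of the coordinates. It has $19^3=6859$ crossings and $6\cdot19^2=2166$ endpoints. Let $G$ be an affine copy of it in $\{\xi_2>10\}$ in which the direction $(1,1,1)$ becomes $(0,1,0)$. Let $G^*$ be a copy in which it becomes $(0,-1,0)$, moved far away in direction $(0,1,0)$. The segments of $G$ and $G^*$ and the four segments of Step 1 are called {\em tracks}.

Join each endpoint of a track to three non-collinear crossings by segments, called {\em links}. For the endpoints in $G^*$ use crossings of $G$, for all others use crossings of $G^*$, and use no crossing twice. This can be done greedily, since $6859-3(2166+8)>19$. If $G^*$ is far enough away, then
\begin{itemize}
\item[(i)] the links miss the cap, and each link leaves its crossing in a direction whose three grid coordinates are positive.
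\end{itemize}
Now apply to $G^*$ a generic affine map close to the identity. The following conditions fail only on proper algebraic sets of such maps.
\begin{itemize}
\item[(ii)] A link meets the tracks and the other links only in its endpoints.
\item[(iii)] At an endpoint of a track with direction $u$, any three among $u$ and the three link directions are independent. For each of these link directions $v$, the span of $u$ and $v$ contains neither $w$ nor an axis of the grid in which the link ends.
\end{itemize}

{\em Step 3: strips.} Replace each track $J$ by the {\em strip} $J+[0,\delta]w$, with base $J$. Prolong its two diagonals by $\delta$ at both ends, and assign one of them to each endpoint of $J$. The end of the prolonged diagonal near that endpoint is its {\em branch point}. Redraw the three links from the branch point, and prolong them by $\delta$ beyond it. Fix $\delta$ so small that (i) and (iii) still hold, where $u$ is now the direction of the diagonal, and that objects which were disjoint remain so.

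A link crosses the plane of its initial strip only in the branch point, and the planes of its three final strips only in the crossing. These three strips meet only in the crossing. Hence, outside the cap, the only contacts are of the following kinds: a strip and its two prolonged diagonals; a prolonged diagonal and its three links, at the branch point; three strips and at most one link, at a crossing.

{\em Step 4: rods.} We replace each prolonged diagonal and each link by a thin rod. Let $t>0$ be small, and translate each strip of $G$ and $G^*$, with its diagonals, by $t^2w$.

For a diagonal, let $u$ point along it away from the branch point. Write $u=v_1+v_2+v_3$ with $v_j$ parallel to the $j$-th link. Then $b_j=(v_{j+1}-v_j)/3$ and $x_j=b_j+v_j$ define a model, since $x_j-b_{j-1}=u/3$. Let $\varphi$ be the linear part of an equation of the plane of the strip, taken with opposite signs for the two diagonals.

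For a link, use grid coordinates with origin at its crossing and unit $t^2$. The bases of the three strips lie on the line $L_1=\{(\tau,1,-1):\tau\in\R\}$ and its cyclic images $L_2$ and $L_3$. The strips lie in
\begin{equation}\label{quarter}
\{\xi_2\ge1,\ \xi_3\le-1\},\quad\{\xi_3\ge1,\ \xi_1\le-1\},\quad\{\xi_1\ge1,\ \xi_2\le-1\},
\end{equation}
so they are now disjoint, as they are at the unused crossings. Let $u=(u_1,u_2,u_3)$, with $u_j>0$, be the direction of the link. The points
$$b_1=(-1-2u_1/u_3,\,1,\,-1),\qquad x_1=(1+2u_1/u_2,\,1,\,-1)$$
and their cyclic analogues define a model with these lines, since $x_2-b_1=(2/u_3)u$. If this is the $j$-th link of a diagonal, take two linear forms from the model of that diagonal. The form $\varphi$ belongs to the plane $\Pi_j$ and is positive towards the outer side. The form $\tilde\varphi$ belongs to the plane through $L_j$ and $d_{j+1}$, and is normalized so that $\tilde\varphi\to\varphi$ as $\lambda\to0$.

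By (iii), Lemma \ref{extreme} applies to every model. Fix an index $i$ for each model, and one small $\lambda$, that serve for $\varphi$ and, in the case of a link, also for $\tilde\varphi$.

Shrink the model of a diagonal by the factor $t$, and translate it so that its point $d_i$ is the branch point. Replace its line $L_j$ by the line through its point $d_j$ and the distinguished point $d_i$ of the model of the $j$-th link. Take as apex the other end of the prolonged diagonal. For the $j$-th link keep the lines and the points $d_1,d_2,d_3$ of its model, and take the apex on the new line just drawn, at distance $\delta$ beyond the point $d_j$ of the diagonal's model. For small $t$ these data determine rods. Magnified by $1/t$ and $1/t^2$, respectively, they converge to their models as $t\to0$. The side $[a,d_i]$ of a diagonal rod holds its diagonal, the side $[a,d_i]$ of a link rod holds a bar of a diagonal rod, and the strips hold the bars of the link rods.

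{\em Step 5: contacts.} As $t\to0$, the rods converge to the segments of Step 3. So only the contacts listed there have to be examined.

By Lemma \ref{extreme}, a diagonal rod lies strictly on one side of the plane of its strip, except for $[a,d_i]$. The two rods of a strip lie on opposite sides, so they meet only in its centre.

Consider a diagonal rod and the link rod on its line $L_j$. The quadrilaterals $K_j$ and $K_{j-1}$ lie in the inner closed half-space of $\Pi_j$. The plane through $L_j$ and $d_{j+1}$ contains the side $[b_j,d_{j+1}]$ of $K_{j+1}$, so $K_{j+1}$ lies in its inner closed half-space, the one containing $b_{j+1}$. By Lemma \ref{extreme}, the link rod lies strictly outside both planes, except for its side on $L_j$. So it meets $K_j$, $K_{j-1}$ and $K_{j+1}$ in the bar, in $x_j$ and in $b_j$, respectively, and only one of its quadrilaterals is involved. The three link rods are disjoint, since they lie within $O(t^2)$ of three lines whose distances are of order $t$.

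Consider a link rod and the strip on its line $L_1$. The vector $(0,1,-1)$ points to the outer side of $\Pi_1$, so the strip meets $K_1$ in the bar and $K_3$ in $x_1$. All corners of $K_2$ other than $b_1$ have $\xi_3\ge1$. By \eqref{quarter} the strip meets $K_2$ only in $b_1$. The other two strips behave in the same way.

This proves (C1)--(C3) for small $t$, which we now fix. The nodes in three quadrilaterals are the apices, the points $b_j$, and $n_1,n_2,n_3$ with their images. At $b_j$, the planes of $K_j$ and of the holder of its bar meet in $L_j$, which crosses $\Pi_{j+1}$. At the other nodes independence is immediate. So (C4) holds.

{\em Step 6: bending.} In each rod, push $a$ and $d_i$ slightly outwards along the diagonals of $K_i$, and rebuild the rod from the same three lines. In the same way, push outwards along their diagonals the corners $n_5$ and $n_5'$ and the ends of the bases of the four strips on the cap. Every diagonal held by a base stays on its line. Hence all quadrilaterals except the grid strips are now bent as required, and this survives much smaller changes.

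In each grid strip draw a very flat parabolic arc through the ends of the base. Replace the line of each bar that the strip holds by the tangent to the arc over the corresponding crossing. Tilt the planes of the link rods so that they contain these tangents, and let the nodes follow by (C4). The bars are short compared with the distance between crossings. So their endpoints and the ends of the base are now in convex position, and we have a bending.

Finally, all nodes except $n_1$ and $n_1'$ have $\xi_2>0$. For large $R$ the projective map $\xi\mapsto\xi/(1+R\xi_2)$ takes them close to the origin. It fixes $E$ and preserves $\xi_3/\xi_2$. So for large $R'$ it takes them into the interior of $T=[E,(0,1,R'),(0,1,-R')]$.
\end{proof}

We now fill the rest of $T$. It is important to do this while the quadrilaterals are still flat, so that the new vertices do not depend on $\eta$.

For $Q\in\cQ$, call the side of its plane on which $H([p,c_k])$ lies the upper side. The {\em upper triangles} of $Q$ are $[p,q,c_k]$ and the $[p,c_{j-1},c_j]$. The {\em lower triangles} are $[p,q,c_0]$ and the $[q,c_{j-1},c_j]$. Together with its two holders, $Q$ divides a neighbourhood of its centre into four convex {\em wedges}. A wedge $W$ has a diagonal $D_W$ as its edge. It rests, from above or from below, on one of the halves into which $D_W$ cuts $Q$. The upper, respectively lower, triangles in this half and the border edges in this half are said to belong to $W$. Let $W^*$ be the wedge of $H(D_W)$ to which the border edge $D_W$ belongs and which is on the same side of $H(D_W)$ as $W$.

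Subdivide the boundary of each $Q$ at the nodes and centres on it, and join it to the centre of $Q$. By (C1)--(C3), the resulting triangles and the boundary of $T$ form a simplicial complex. Extend it by (B) to a triangulation of $T$. For each wedge $W$ choose a point $x_W$ on its bisector, very close to the centre. Form the following tetrahedra.
\begin{itemize}
\item[(a)] The tetrahedra of the triangulation, with each vertex that is a centre replaced by $x_W$, where $W$ is the wedge in which the tetrahedron lies there.
\item[(b)] The pyramids $[x_W,\Delta]$, where the triangle $\Delta$ belongs to $W$.
\item[(c)] The tetrahedra $[D_W,x_W,x_{W^*}]$.
\end{itemize}

\begin{lemma}\label{fill}
Apart from the facets of $T$ and the upper and lower triangles, each facet of these tetrahedra belongs to two of them, which lie on opposite sides of it.
\end{lemma}

\begin{proof}
This is clear for facets in (a) that do not come from a quadrilateral, and for facets between two pyramids of the same wedge. Four kinds of facets remain.

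Let $B$ be a border edge that belongs to $W$ and is not a diagonal. Then $[B,x_W]$ is a facet in (a) and in (b). Turning about $B$, we meet first the quadrilateral, then $x_W$ at a small angle, and then the fourth vertex from (a), all within an angle less than $\pi$.

The triangles $[D_W,x_{W^*}]$ and $[D_W,x_W]$ are each a facet in (b) and in (c). Turning about $D_W$ through $W$, we meet $H(D_W)$, $x_{W^*}$, $x_W$ and the quadrilateral of $W$, in this order.

Finally, let $D_W=[r,s]$. Then $[r,x_W,x_{W^*}]$ is a facet in (c) and in (a). The fourth vertex $y$ from (a) is on the same side of $H(D_W)$ as $x_W$. So $(r,x_W,x_{W^*},y)$ has the orientation of $(r,s,x_{W^*},x_W)$, which is opposite to that of $(r,x_W,x_{W^*},s)$.
\end{proof}

Next apply a bending that is so small that the tetrahedra (a)--(c) keep their orientations. Then move the planes of the quadrilaterals into general position, again very little. By (C4) we can arrange that all planes and points are rational, and that the plane of $Q$ contains no vertex other than the nodes of $Q$. Let $f_Q$ be an equation of this plane that is positive on the upper side, and let $\cF$ be the set of all $f_Q$. Using (C4) once more, move each node linearly in $\eta$ so that, for every $Q$,
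$$f_Q(p)=\eta,\qquad f_Q(q)=-\eta,\qquad f_Q(c_j)=0.$$
Let $\cK$ consist of the tetrahedra $S_j=[p,q,c_{j-1},c_j]$, $1\le j\le k$, for all $Q$.

At $\eta=0$, every line through two of the $c_j$ has $p$, $q$ and the centre strictly on one side. So $S_j$ is then a convex quadrilateral with diagonals $[p,c_j]$ and $[q,c_{j-1}]$. For $i<j<l$, the point $c_j$ is interior to the triangle spanned by $c_i$, $c_l$ and the midpoint of $[p,q]$. Hence, for small $\eta>0$,
\begin{equation}\label{inside}
c_j\in\operatorname{int}[p,q,c_i,c_l]\qquad\hbox{for }i<j<l.
\end{equation}
The top facets of $S_j$ are $[p,c_{j-1},c_j]$ and $[p,q,c_j]$, and its bottom facets are $[q,c_{j-1},c_j]$ and $[p,q,c_{j-1}]$. By Lemma \ref{fill} and (M), $\cK$ and the tetrahedra (a)--(c) triangulate $T$. An affine map depending on $\eta$ takes $T$ and $E$ to the given tetrahedron and edge. This gives (L1), and $E$ is an edge of a member of $\cK$.

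By Cramer's rule, the coordinates of $y\in\R^4$ with respect to $S_j$ are, up to a common factor,
\begin{equation}\label{cramer}
\gamma_v\,f_Q(y)+O(\eta|y|),
\end{equation}
where $(\gamma_v)$ is the affine dependence among the four vertices at $\eta=0$. So if $|f_Q(y)|>C\eta|y|$, the vertices with non-negative coordinates form a diagonal of $S_j$. This diagonal is an edge of $S_{j-1}$ or $S_{j+1}$, whose further vertex is a node of $Q$. Or else it is a diagonal of $Q$, and hence an edge of a tetrahedron of the holder, which has two vertices outside $S_j$. This proves (L3), and also (L2) for the vertices that are not nodes of $Q$.

It remains to consider $y=c_l$ with $l>j$; the case $l<j-1$ is symmetric. By \eqref{inside}, only the coordinate at $c_j$ is non-negative. As $0<j<k$, the node $c_j$ is a corner of another quadrilateral. So it is a vertex of a member of $\cK$ whose vertices are not all nodes of $Q$. This proves (L2) and the proposition.

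\section{Proof of Theorem \ref{pspace}}

A sequence of flips can be guessed step by step in polynomial space, so both problems are in PSPACE by Savitch's theorem. For hardness we first build a niche whose floor and walls cannot be removed.

Let $e_1,e_2,e_3$ be the standard basis. With indices modulo $3$, set $w_i=3e_{i+2}-e_{i+1}$, $F=[w_1,w_2,w_3]$ and $\Gamma=[F,(-1,-1,-1)]$. Let $\Sigma$ be the surface formed by the {\em floor} $\Delta=[e_1,e_2,e_3]$, the three {\em walls} $[e_{i+1},e_{i+2},w_i]$, and the three triangles $[e_{i+2},w_i,w_{i+1}]$. Their planes are
$$\xi_1+\xi_2+\xi_3=1,\qquad\xi_i=0,\qquad2\xi_i+6\xi_{i+1}+3\xi_{i+2}=3.$$
The $e_i$ are interior to $\Gamma$, and the projection along $(1,1,1)$ maps $\Sigma$ bijectively onto $F$. Let $N\subset\Gamma$ be the twisted prism bounded by $\Sigma$ and $F$, let $P$ be the closure of $\Gamma\setminus N$, and let
$$V=\{\xi_1,\xi_2,\xi_3\ge0,\ \xi_1+\xi_2+\xi_3\ge1\}.$$
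The interior of $V$ misses $\Sigma$, so $V\cap\Gamma\subset N$. No $w_i$ lies in $V$. The part of $\operatorname{int}V$ beyond $F$ meets none of the seven planes. So each of its points $y$ {\em sees} $\Sigma$, that is, the projection from $y$ maps $\Sigma$ bijectively onto $F$. The seven tetrahedra joining $y$ to $\Sigma$ then form a triangulation $y\Sigma$ of $N\cup[F,y]$.

\begin{lemma}\label{niche}
There is a lock on $P$ in which the floor and the walls are facets of members of $\cK$.
\end{lemma}

\begin{proof}
Assign the edge $[e_1,e_2]$ to the floor and the edge $[e_{i+2},w_i]$ to the $i$-th wall. The prism $N$ is convex along these edges. Let $[r,s,t]$ be one of the four triangles and $[r,s]$ its edge. Very near the midpoint of $[r,s]$, choose $d$ in the plane of the triangle beyond this edge, and $z$ on the outer side of this plane. The four pairs of tetrahedra $[r,s,t,z]$, $[r,s,d,z]$ form a simplicial complex with $\Sigma$ and the boundary of $\Gamma$. By (B) they belong to a triangulation of $P$. We may assume that it is rational, and that the plane of $[r,s,t]$ contains no vertices other than $r,s,t,d$.

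Move $d$ by a multiple of $\eta$ to the outer side, and flip the pair into $[r,s,t,d]$, $[t,d,r,z]$, $[t,d,s,z]$. The first of these is flat at $\eta=0$, with diagonals $[r,s]$ and $[t,d]$. For each of the eight diagonals $D$ in turn, take a tetrahedron at $D$ that is not flat at $\eta=0$. Star it twice at interior points, to obtain a tetrahedron spanned by $D$ and two new points. Fill this with an affine copy of the lock of the proposition, with $E$ mapped to $D$.

Choose the new points generically. At $\eta=0$ the line of $D$ contains no further vertex, and affine maps that fix this line pointwise move each point off the line freely. So the planes of each copy contain no vertex outside that copy, and the four planes above contain no new vertex. Let $\cK$ consist of the four flat tetrahedra and the sets $\cK$ of the eight copies, and take all these planes. For a flat tetrahedron, \eqref{cramer} applies, and each diagonal is an edge of a member of $\cK$ with two vertices outside it. So (L2) and (L3) hold.
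\end{proof}

The next lemma moves the centre of a starring by flips, as \cite[Lemma 2]{LR} does by elementary moves. We use it after a small perturbation into general position.

\begin{lemma}\label{sweep}
Let $y$ and $y'$ lie beyond $F$ and see $\Sigma$, and let the line through them miss $F$. In the two triangulations of $\{w_1,w_2,w_3,y,y'\}$, replace $[F,y]$ by $y\Sigma$ and $[F,y']$ by $y'\Sigma$. The results are related by flips between two and three tetrahedra.
\end{lemma}

\begin{proof}
Project $\Sigma$ from $y$ onto a triangle in a plane parallel to $y'-y$, and regard $y'-y$ as pointing downwards. Let $\gamma$ be a monotone edge path from the leftmost to the rightmost vertex. Join the triangles of $\Sigma$ above $\gamma$ to $y$, those below $\gamma$ to $y'$, and the edges of $\gamma$ to $[y,y']$. The lower and the upper boundary path give the two triangulations in question.

The vertical order of the triangles of a plane triangulation is acyclic. So unless $\gamma$ is the upper path, it contains the whole lower boundary of some triangle $G$ above it. The points $y$ and $y'$ lie on the same side of $G$. Hence $y'$ is beyond exactly those facets of $[G,y]$ that join $y$ to a lower edge of $G$. So $[G,y]$ and the joins of these one or two edges to $[y,y']$ triangulate $[G,y,y']$. Flipping them moves $\gamma$ across $G$.
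\end{proof}

We use the following theorem of Hearn and Demaine \cite{HD,HDbook}. Consider a simple planar cubic graph whose vertices are marked OR or AND, with a distinguished edge at each AND vertex. An orientation is {\em legal} if each OR vertex has an incoming edge and, at each AND vertex, the distinguished edge or both other edges are incoming. It is PSPACE-complete to decide whether two legal orientations are connected, through legal orientations, by reversals of single edges.

We restate this in terms of sets of half-edges, called {\em clauses}. The two halves of an edge form a negative clause. The three half-edges at an OR vertex form a positive clause. An AND vertex with distinguished half-edge $i$ and further half-edges $j,k$ gives the positive clauses $\{i,j\}$ and $\{i,k\}$. A {\em selection} $\chi$ picks an element of each clause, so that no half-edge is picked by clauses of both signs.

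If the negative clauses are taken to pick the tails of the edges, a selection gives a legal orientation, and every legal orientation arises in this way. Before a legal reversal, the positive clauses can be switched one at a time to half-edges that remain incoming. So it is PSPACE-hard to decide whether two selections are connected by changes in one clause at a time.

Take a spanning tree of the dual graph, and add a branch across each edge that it does not cross. A thin neighbourhood of this tree is a disc that contains no vertex and meets every edge in one arc. Its boundary crosses each half-edge once. Number the half-edges $1,\dots,m$ along this boundary. Number the clauses of each sign $1,2,\dots$ by decreasing value of $\max C-\min C$. By planarity,
\begin{equation}\label{nest}
\parbox{0.85\textwidth}{if a clause $C'\ne C$ of the same sign has an element strictly between two elements of $C$, then $C'$ has a larger number than $C$.}
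\end{equation}

Set $u_i=(i,2m^2-i^2)\in\R^2$ and $H=10m^2$. For $i\le i'$ the linear form $\lambda_{ii'}(\xi_1,\xi_2)=((i+i')\xi_1+\xi_2)/(2m^2+ii')$ satisfies
\begin{equation}\label{lambda}
\lambda_{ii'}(u_k)=1-\frac{(k-i)(k-i')}{2m^2+ii'}.
\end{equation}
The $j$-th positive clause $C$ gets the point $b_C=(0,0,H+j)$ and the {\em tips} $y(C,i)=(u_i,-1)$, $i\in C$. The $j$-th negative clause gets $b_C=(0,0,-H-j)$ and the tips $y(C,i)=(u_i,1)$. If $C$ and $C'$ have opposite signs and contain $i$, then $[b_C,y(C,i)]$ and $[b_{C'},y(C',i)]$ cross. By \eqref{lambda}, the cone from $b_C$ over the tips of $C$ contains no other tip. It also contains no other $b_{C'}$.

For each $C$, choose a horizontal triangle that has the tips of $C$ in its interior and is very close to their convex hull. Map $\Delta$ to a very small homothetic copy of this triangle with centroid $b_C$, and map the origin to the centre of the homothety. This affine map gives copies $\Delta_C,F_C,\Gamma_C,\Sigma_C,V_C$ and a copy of the lock of Lemma \ref{niche}, with set $\cK_C$. Here `very' means to within a suitable inverse power of $m$. Let $A$ consist of all tips and all vertices of these locks. Then the following holds.
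\begin{itemize}
\item[(A1)] The points of $A$ in $V_C$ are the vertices of $\Delta_C$ and the tips of $C$. These tips are interior to $V_C$, and they lie beyond $F_C$ and see $\Sigma_C$.
\item[(A2)] If $C$ and $C'$ have opposite signs and contain $i$, then $[\Delta_C,y(C,i)]$ and $[\Delta_{C'},y(C',i)]$ have a common interior point.
\end{itemize}

We make three further choices, each so small that (A1) and (A2) persist. First, translate the $l$-th lock by $l\tau$ times a fixed vector that is parallel to no plane of any lock. For all but polynomially many $\tau$, at $\eta=0$ no plane of a lock contains a point of $A$ outside that lock. Second, choose $\eta$ so that all points of $A$ are harmless for every $\cK_C$. This is possible by (L2) and (L3). Third, move the $k$-th point of $A$ by $\rho(k,k^2,k^3)$, as in \cite{EC}. Every orientation determinant is a polynomial in $\rho$ whose leading coefficient is a Vandermonde determinant. So $A$ is in general position for small $\rho$, and its points remain harmless. From now on $V_C$ is bounded by the planes of the moved floor and walls. All conditions concern signs of rational polynomials of bounded degree and polynomial bit size. Hence $\tau$, $\eta$ and $\rho$ can be taken of polynomial bit size, and $A$ is computed in polynomial time.

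Let $A_0$ consist of the tips and the vertices of all $\Gamma_C$. Call a triangulation of $A_0$ {\em adapted} to a selection $\chi$ if it is regular and contains $\Gamma_C$ and $[F_C,y(C,\chi(C))]$ for every $C$.

\begin{lemma}\label{heights}
Let the selections $\chi$ and $\chi'$ differ at most in the clause $C_0$. There is a regular subdivision of $A_0$ that has all $\Gamma_C$ and all $[F_C,y(C,\chi(C)),y(C,\chi'(C))]$ as cells. It can be found in polynomial time.
\end{lemma}

\begin{proof}
By symmetry let $C_0$ be positive, and let $i\le i'$ be the indices that it picks. For each $C$, let $\lambda_C$ be the form in \eqref{lambda} for the indices $\chi(C)$ and $\chi'(C)$, and let $h_C$ be the last coordinate of $b_C$. For each index $k$, at most one of the two tips $(u_k,\pm1)$ is picked by $\chi$ or $\chi'$. Give it the height $W$ if $i<k<i'$, and the height $0$ otherwise. The number $W\ge1$ is fixed below. Define a convex function $g$ by $g=0$ on $[-H,H]$, $g(z)=W(z+H)^2$ for $z\le-H$, and
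$$g(z)=(z-H)^2+W\max(0,\,z-h_{C_0}-1/2)\qquad\hbox{for }z\ge H.$$
Let $\ell_C$ be the tangent to $g$ at $h_C$, and let $s_C\ge2$ be the absolute value of its slope. Set
$$\varphi_C(u,z)=\ell_C(z)+a_C\lambda_C(u),$$
where $a_C$ is chosen so that $\varphi_C$ equals the common height $\omega_C$ at the tips picked by $C$. Since $\ell_C\le0$ on $[-H,H]$, we have $a_C\ge Hs_C$. If $\omega_C=W$, then by \eqref{nest} $C$ is negative or comes after $C_0$, and so $s_C\ge W$. Thus always $\omega_C\le s_C$.

Consider a tip that is picked, but not by $C$. If its index is not between those picked by $C$, then \eqref{lambda} shows that at this tip
$$\varphi_C\le\omega_C+2s_C-\frac{a_C}{3m^2}\le-\frac{s_C}3.$$
Otherwise $C=C_0$, and there $\varphi_C\le2s_C+a_C$. This bound does not depend on $W$, and we let $W$ exceed it by $1$. Also $\varphi_C(b_{C'})\le\varphi_{C'}(b_{C'})-1$ for $C'\ne C$.

All these inequalities hold with a margin of at least $1/2$, and all coefficients are bounded by a power of $m$. So they persist when each $b_{C'}$ is replaced by the points of the very small tetrahedron $\Gamma_{C'}$, the tips are moved, and $\varphi_C$ is corrected to keep the value $\omega_C$ at the tips picked by $C$. Give the vertices of $F_C$ the heights $\varphi_C$, and the fourth vertex of $\Gamma_C$ a height slightly above $\varphi_C$. Give large heights to the tips that are not picked. These heights have the required cells.
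\end{proof}

Taking $\chi'=\chi$ and perturbing the heights, we find in polynomial time a triangulation adapted to $\chi$. In it, replace each pair $\Gamma_C$, $[F_C,y]$ by the lock of $C$ and $y\Sigma_C$. This gives a triangulation $\alpha_\chi A$. It is full, since the tips are extreme points of $A$ by \eqref{lambda}. We claim that $\alpha_\chi A\sim\alpha_\psi A$ if and only if the selections $\chi$ and $\psi$ are connected.

Suppose that they are connected. The heights that produce the cells prescribed by a selection form an open convex cone. By (R), a generic segment in this cone joins any two adapted triangulations by flips that keep these cells. Such flips neither insert nor remove a vertex, and they are also flips of the corresponding triangulations of $A$.

Now let $\chi$ and $\chi'$ differ in one clause. Perturb the heights of Lemma \ref{heights} so that all cells except the one with five points become tetrahedra. The two triangulations of that cell give triangulations adapted to $\chi$ and to $\chi'$. The line through the two tips is nearly horizontal and misses $F_{C_0}$. So Lemma \ref{sweep} connects the corresponding triangulations of $A$. Hence $\alpha_\chi A\sim\alpha_\psi A$, and only flips between two and three tetrahedra have been used.

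Conversely, let $\beta A\sim\alpha_\chi A$, with flips of any kind. By Lemma \ref{rigid}, $\beta A$ contains every $\cK_C$, so all floors and walls are among its faces. Let $[\Delta_C,y]$ be the tetrahedron of $\beta A$ on the side of $\Delta_C$ that faces $F_C$. No wall enters its interior, so $y\in V_C$. By (A1), $y$ is a tip of $C$. By (A2), these tips define a selection. A flip involves five points, and the triangles $\Delta_C$ have no vertices in common. So a flip changes this selection in at most one clause. Therefore a sequence of flips from $\alpha_\chi A$ to $\alpha_\psi A$ connects $\chi$ to $\psi$. This proves Theorem \ref{pspace}.

\begin{thebibliography}{99}\small

\bibitem{AP} K. Adiprasito and I. Pak, {\em All triangulations have a common stellar subdivision}, arXiv:2404.05930.

\bibitem{BDR} A. Below, J. A. De Loera and J. Richter-Gebert, {\em The complexity of finding small triangulations of convex 3-polytopes}, J. Algorithms 50 (2004), 134--167.

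\bibitem{Bing} R. H. Bing, {\em The geometric topology of 3-manifolds}, Amer. Math. Soc., Providence, RI, 1983.

\bibitem{DRS} J. A. De Loera, J. Rambau and F. Santos, {\em Triangulations: structures for algorithms and applications}, Springer, Berlin, 2010.

\bibitem{Dorfer} J. Dorfer, {\em Flip distance between triangulations of convex polygons is NP-complete}, arXiv:2602.22874.

\bibitem{EPW} H. Edelsbrunner, F. P. Preparata and D. B. West, {\em Tetrahedrizing point sets in three dimensions}, J. Symbolic Comput. 10 (1990), 335--347.

\bibitem{EC} I. Z. Emiris and J. F. Canny, {\em A general approach to removing degeneracies}, SIAM J. Comput. 24 (1995), 650--664.

\bibitem{GKZ} I. M. Gel'fand, M. M. Kapranov and A. V. Zelevinsky, {\em Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, Boston, 1994.

\bibitem{HD} R. A. Hearn and E. D. Demaine, {\em PSPACE-completeness of sliding-block puzzles and other problems through the nondeterministic constraint logic model of computation}, Theoret. Comput. Sci. 343 (2005), 72--96.

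\bibitem{HDbook} R. A. Hearn and E. D. Demaine, {\em Games, puzzles, and computation}, A K Peters, Wellesley, MA, 2009.

\bibitem{Joe} B. Joe, {\em Construction of three-dimensional Delaunay triangulations using local transformations}, Comput. Aided Geom. Design 8 (1991), 123--142.

\bibitem{Khoury} M. Khoury, {\em Flip graphs for eight points in three dimensions are connected}, arXiv:2609.14797.

\bibitem{Lawson} C. L. Lawson, {\em Transforming triangulations}, Discrete Math. 3 (1972), 365--372.

\bibitem{LR} M. Ludwig and M. Reitzner, {\em Elementary moves on triangulations}, Discrete Comput. Geom. 35 (2006), 527--536.

\bibitem{MO} J. S. B. Mitchell and J. O'Rourke, {\em Computational geometry column 42}, arXiv:cs/0108021.

\bibitem{RS} J. Ruppert and R. Seidel, {\em On the difficulty of triangulating three-dimensional nonconvex polyhedra}, Discrete Comput. Geom. 7 (1992), 227--253.

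\bibitem{Santos00} F. Santos, {\em A point set whose space of triangulations is disconnected}, J. Amer. Math. Soc. 13 (2000), 611--637.

\bibitem{Santos05} F. Santos, {\em Non-connected toric Hilbert schemes}, Math. Ann. 332 (2005), 645--665.

\bibitem{Santos06} F. Santos, {\em Geometric bistellar flips: the setting, the context and a construction}, Proceedings of the International Congress of Mathematicians, Madrid, 2006; arXiv:math/0601746.

\bibitem{Sch} E. Sch\"onhardt, {\em \"Uber die Zerlegung von Dreieckspolyedern in Tetraeder}, Math. Ann. 98 (1928), 309--312.

\end{thebibliography}

\end{document}
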